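# Diophantine exponents of periods in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The periods of Anderson $t$-motives, such as the Carlitz period and the Carlitz zeta and multizeta values, can be approximated by rational functions much better than a random Laurent series. We prove that the irrationality exponent of an irrational period over $\mathbf F_q(\theta)$ is nevertheless a rational number, as are the exponents of linear forms and of simultaneous approximation of independent periods. The main step is an asymptotic formula for the height of a vector produced by iterating Frobenius. As an application, every Carlitz zeta value over $\mathbf F_2[\theta]$ has irrationality exponent $2$. We also show that the value of a general Mahler function in positive characteristic can have a transcendental irrationality exponent.

**Keywords:** $t$-motives, periods, irrationality exponent, Carlitz zeta values, heights

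**MSC:** 11J61, 11J82, 11J93

## 1 Introduction

This paper studies rational approximation to the special values of function field arithmetic. Let $q$ be a power of a prime $p$, let $K=\mathbf F_q(\theta)$ and $K_\infty=\mathbf F_q((1/\theta))$, and write $|x|=q^{\deg x}$.

For $\boldsymbol\xi\in K_\infty^n$, the exponents $w(\boldsymbol\xi)$ and $\lambda(\boldsymbol\xi)$ are the suprema of the $w$ and $\lambda$ for which
$$|x_0+x_1\xi_1+\dots+x_n\xi_n|\le|\mathbf x|^{-w},\qquad\text{respectively}\qquad\max_i|x_0\xi_i-x_i|\le|\mathbf x|^{-\lambda},$$
has infinitely many solutions $\mathbf x\in\mathbf F_q[\theta]^{n+1}$. Taking $\boldsymbol\xi=(\xi,\dots,\xi^n)$ gives the exponents $w_n(\xi)$ and $\lambda_n(\xi)$. The irrationality exponent is $\mu(\xi)=1+w_1(\xi)$.

In characteristic $0$ one expects periods to have the same exponents as almost all numbers. In characteristic $p$ this is false, because Frobenius manufactures exceptionally good approximations. It is natural to ask which exponents can then occur.

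### 1.1 Results

Periods are defined in Definition 2.1. They include the Carlitz period, the zeta and multizeta values of $\mathbf F_q[\theta]$, and those periods, quasi-periods and logarithms of algebraic points of Drinfeld $\mathbf F_q[\theta]$-modules over $\overline K$ that lie in $K_\infty$.

**Theorem 4.2.2** (Rationality of exponents)**.** *Let $\xi_1,\dots,\xi_n\in K_\infty$ be periods such that $1,\xi_1,\dots,\xi_n$ are linearly independent over $K$. Then $w(\boldsymbol\xi)$ and $\lambda(\boldsymbol\xi)$ are rational numbers. In particular, for a transcendental period $\xi\in K_\infty$, the exponents $\mu(\xi)$, $w_n(\xi)$ and $\lambda_n(\xi)$ are all rational.*

We deduce this from Theorem 4.2.1, which treats arbitrary weighted systems of linear forms. The proof does not give an algorithm for the exponents in general, but it does allow some of them to be computed.

Write the Carlitz period as $\tilde\pi=\theta(-\theta)^{1/(q-1)}\pi_0$, where
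$$\pi_0=\prod_{i\ge1}(1-\theta^{1-q^i})^{-1}.$$
Let $\zeta(s)$ be the sum of $a^{-s}$ over the monic $a\in\mathbf F_q[\theta]$.

**Theorem 4.3.1** (Powers of the Carlitz period)**.** *Let $s\ge1$ be an integer.*

1. *If $q-1$ does not divide $s$, then $\mu(\pi_0^s)\le(q-1)/\gcd(s,q-1)$, with equality when $s$ divides $q-1$.*
2. *If $q-1$ divides $s$, then $\mu(\zeta(s))=\mu(\pi_0^s)\le q$, with equality when $s=q-1$.*

*Thus $\mu(\pi_0)=\max(2,q-1)$, and if $q=2$ then $\mu(\zeta(s))=2$ for every $s\ge1$.*

Periods come from difference equations with a full matrix of solutions. A single solution is not enough for rationality.

**Theorem 4.4.1** (A transcendental exponent)**.** *Let $q\ge16$. There is a vector $\mathbf f$ over $K[[z]]$, convergent at $z=\theta^{-q}$ and satisfying $\mathbf f(z)=M(z)\mathbf f(z^q)$ with $M$ invertible over $K(z)$, such that one coordinate of $\mathbf f(\theta^{-q})$ has a transcendental irrationality exponent.*

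### 1.2 Motivation and history

Mahler [M49] observed that Liouville's inequality can be sharp in characteristic $p$, so the analogue of Roth's theorem fails. De Mathan [dM] proved that the irrationality exponent is rational for the algebraic series of "class I". Schmidt [Sc] and Thakur [Th] showed that every rational value at least $2$ occurs for an algebraic series. Algebraic series are periods, so Theorem 4.2.2 applies to them, but our concern is the transcendental case.

The qualitative theory of periods is well developed, from Wade's proof [Wa] that $\tilde\pi$ is transcendental to the general theorems of [ABP] and [Pa]. Less is known about exponents. Chérif and de Mathan [CM] obtained irrationality measures for certain zeta values from explicit approximations. That method determines the exponent when the approximations are good enough to exclude all competitors. It already gives, for example, $\mu(\pi_0)$ and $\mu(\zeta(q-1))$ for large $q$, but it cannot certify the value $2$. For $q=2$, Theorem 4.3.1 contains the counterpart of the recent theorem that $\mu(\pi)=2$ [OAI].

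Over the real numbers, Adamczewski and Rivoal [AR] asked whether automatic numbers have rational irrationality exponents. Badziahin [Ba] proved rationality for values of solutions of first order homogeneous Mahler equations. Theorems 4.2.2 and 4.4.1 settle the corresponding question in characteristic $p$: the answer is yes for periods, and no for Mahler values in general.

The main difficulty is cancellation. Exceptional approximations to a period turn out to be rational functions in the entries of a long product of Frobenius twists. Their distance to the period is easy to find, but their numerators and denominators may have a large common factor. Theorem 3.6.1 determines the size of this factor, in the spirit of the gcd theorem of Bugeaud, Corvaja and Zannier [BCZ].

### 1.3 Dependence on previous work

We use Mahler's geometry of numbers [M41], basic properties of Weil heights [BG], and the finiteness of the Picard group of a linear algebraic group [FI]. Several of our techniques have earlier sources.

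- The almost invariant spaces of Lemma 3.3.2 adapt the device of Osgood [Os] and Steinmetz [St], which Wang [Wg] used for function fields.
- Lemma 3.4.1 is the usual Picard–Vessiot argument, as in [Pa, Section 4.2].
- Reading off exponents from slopes of subspaces follows Faltings and Wüstholz [FW].
- The specialization in Lemma 4.3.2 is modelled on the reduction of Hankel determinants modulo a prime in [BHWY].
- The recurrence used in Theorem 4.4.1 is due to Lech [Le].

## 2 Background

We extend $\deg$ to the completed algebraic closure $\mathbf C_\infty$ of $K_\infty$. The degree of a vector is the largest degree of a coordinate. For nonzero $\mathbf x\in K^d$, the height $h(\mathbf x)$ is the degree of a primitive vector of $\mathbf F_q[\theta]^d$ proportional to $\mathbf x$. The height of a subspace $W\subset K^d$ is that of its Plücker vector, and $h(W)=h(W^\perp)$.

For a matrix $\Psi$ of power series in $t$, the twist $\Psi^{(1)}$ is obtained by raising every coefficient to the $q$-th power.

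**Definition 2.1.** A **period system** consists of a matrix $A\in M_r(K[t])$ and an entire series $\Psi=\sum_i\psi_it^i$, whose coefficients $\psi_i\in M_r(E)$ lie over a finite separable extension $E/K_\infty$, such that
$$\Psi=A\Psi^{(1)},\qquad\det\Psi(\theta)\ne0.$$
Let $\mathcal P$ be the $K$-span of the entries of all the matrices $\Psi(\theta)$. It is a ring, since period systems are closed under tensor products. A **period** is an element of its fraction field.

**Example 2.2.** Suppose a rigid analytically trivial Anderson $t$-motive is given by matrices $\Phi,\Psi$ as in [ABP], and that $A=\Phi^{(1)}$ has entries in $K[t]$. By [ABP, Proposition 3.1.3], $\Psi$ is entire and its coefficients generate a finite extension $E/K_\infty$. The functional equation gives $E=K_\infty E^q$, so $E$ is separable. The zeros of $\det\Psi$ are among $\theta^q,\theta^{q^2},\dots$. Hence $(A,\Psi)$ is a period system. This covers $\tilde\pi$ and the zeta and multizeta values [AT].

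More generally, let $A$ be defined over a finite Galois extension of $K$ with basis $(e_i)$, and assume all its conjugates are rigid analytically trivial. Multiplying the direct sum of their trivializations by $(\gamma e_i)_{i,\gamma}\otimes1$, where $\gamma$ runs over the Galois group, gives a period system over $K$. In particular $K^{\rm sep}\subset\mathcal P$. Inseparable entries of $A$ are removed by twisting. This loses no elements of $K_\infty$, since $K_\infty^{\rm sep}$ is linearly disjoint from the perfect closure of $K$. Thus the motives attached to Drinfeld modules and their logarithms [CP] are covered as well.

**Lemma 2.3.** *Let $\xi_1,\dots,\xi_n\in K_\infty$ be periods. There are a period system and an element $\kappa\in K_\infty^\times$ such that each $\kappa\xi_i$ is an $\mathbf F_q[\theta]$-linear combination of the entries of $\Psi(\theta)$.*

*Proof.* The Galois group of $K_\infty$ preserves $\mathcal P$. Hence the norm of a common denominator of the $\xi_i$ is a common denominator lying in $\mathcal P\cap K_\infty$. Now take a direct sum of period systems and clear denominators in $K$. ∎

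Given independent linear forms $L_1,\dots,L_d$ on $K_\infty^d$ and real numbers $a_i$, put $\|\mathbf x\|=\max_i(\deg L_i(\mathbf x)+a_i)$. On the $k$-th exterior power put $\|\mathbf w\|=\max_{|I|=k}(\deg L_I(\mathbf w)+a_I)$, where $L_I=\bigwedge_{i\in I}L_i$ and $a_I=\sum_{i\in I}a_i$. We recall two facts about these norms.

- **(N1)** We have $\|\mathbf x_1\wedge\dots\wedge\mathbf x_k\|\le\sum\|\mathbf x_i\|$, with equality for an orthogonal family. Given two such norms, every subspace has a basis orthogonal for both. This holds over any non-archimedean valued field, by Gaussian elimination with largest pivots (compare [GI]).
- **(N2)** If $W\subset K^d$ has dimension $k$ and primitive Plücker vector $\boldsymbol\omega$, then $W$ has a basis of vectors $\mathbf x_i\in\mathbf F_q[\theta]^d$ with $\sum\|\mathbf x_i\|\le\|\boldsymbol\omega\|+k$ [M41].

## 3 Heights of Frobenius sequences

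### 3.1 Overview

Throughout this section we fix a period system. The proof of rationality has the following steps.

(I) We attach to the system a ring of sequences in $K$, and expand these sequences at infinity (Section 3.2).

(II) We prove a counting lemma that produces linear relations with coefficients in this ring (Section 3.3).

(III) We view the sequences as functions on a torsor under a linear algebraic group, which lets us remove common factors (Section 3.4).

(IV) We show that vectors of such functions have rational canonical heights (Section 3.5), and that these govern the heights of the sequences themselves (Section 3.6).

(V) In Section 4 we express each exponent as the slope of a subspace defined over our ring.

### 3.2 Expansion at infinity

After dividing $\Psi$ by a suitable polynomial in $\theta$, we may assume that $A=A(t,\theta)$ with $A(t,y)\in M_r(\mathbf F_q[t,y])$. Write $E=\mathbf F_Q((\varpi))$ and $\Pi=\Psi(\theta)$, and set
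$$B(t,y)=A(t,y)A(t,y^q)\cdots A(t,y^{Q/q}),\qquad y_n=\theta^{Q^n},\qquad B_n=B(\theta,y_0)\cdots B(\theta,y_{n-1}).$$
The entries of $B_n$ are polynomials of degree $O(Q^n)$.

Expanding $\theta$ and $\psi_i$ in powers of $\varpi$ gives Laurent series $y(z)$ and $\psi_i(z)$ over $\mathbf F_Q$. Put
$$\Theta(z)=\sum_i\psi_i(z)\theta^i\in M_r\big(\mathbf F_Q[\theta]((z))\big).$$
Because $\Psi$ is entire, $\Theta$ converges on $0<|z|<1$ for *every* absolute value of $\mathbf F_Q(\theta)$. With $z_n=\varpi^{Q^n}$, we have
$$\Theta(z)=B(\theta,y(z))\,\Theta(z^Q),\qquad y_n=y(z_n),\qquad\Pi=B_n\Theta(z_n).\tag{1}$$
In particular $\Theta$, $B(\theta,y)$ and the $B_n$ have nonzero determinants.

**Definition 3.2.1.** A **Frobenius sequence** is a sequence $u_n=U(\theta,B_n,y_n)$, where $U\in\mathbf F_q[t,X,y]$ and $X$ is an $r\times r$ matrix of variables. We identify sequences that agree for large $n$, and write $\mathcal S$ for the resulting ring. The larger ring $\mathcal R$ is generated by $\mathcal S$ and the constant sequences $\xi\in K_\infty$ that are $\mathbf F_q[\theta]$-linear combinations of the entries of $\Pi$.

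The shift $(\sigma u)_n=u_{n+1}$ acts on $\mathcal S$ by $X\mapsto XB$ and $y\mapsto y^Q$. It does not increase the degree in $X$.

**Lemma 3.2.2.** *If $u\in\mathcal R$ is nonzero, then $u_n\neq0$ for all large $n$, and $\deg u_n=\delta(u)Q^n+O(1)$ for a rational number $\delta(u)$. Thus $\mathcal R$ is a domain and $-\delta$ is a valuation on it.*

*Proof.* By (1), $u_n=g(z_n)$ for a nonzero $g\in\mathbf C_\infty((z))$ convergent on a punctured disc. We may take $\delta(u)=\operatorname{ord}_z(g)\deg\varpi$. ∎

Let $K_m=\mathbf F_q((1/y_m))$ be the field of $Q^m$-th powers in $K_\infty$. Let $V_m(s,T)$ be the $K_m$-span of the elements $\theta^aM(B_m)$, where $0\le a<T$ and $M$ is a monomial in the entries of $X$ of degree at most $s$.

**Lemma 3.2.3.** *For each $u\in\mathcal R$ there is an $s$ with the following property. For all $j,D\ge0$ there is a $T$ such that, for large $m$, the term $u_{m+j}$ differs from an element of $V_m(s,T)$ by a series of degree at most $-DQ^m$. If $u\in\mathcal S$ has degree at most $s$ in $X$, we can arrange that $u_{m+j}\in V_m(s,T)$.*

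*Proof.* The last assertion holds because $u_{m+j}=(\sigma^ju)_m$ and $y_m\in K_m$. For fixed $j$, all terms involved have degree $O(Q^m)$, so the first assertion is preserved by sums and products.

It remains to treat a constant generator $\xi$. Choose $c\in E$ with $\operatorname{Tr}_{E/K_\infty}(c)=1$. The $K_\infty$-linear map $x\mapsto\operatorname{Tr}(c^{Q^m}x)$ fixes $\xi$. By (1) it sends $\Pi$ to
$$B_m\sum_i\operatorname{Tr}(c\psi_i)^{[Q^m]}\theta^i,$$
where the power is taken entrywise. Since $\deg\operatorname{Tr}(c\psi_i)/i\to-\infty$, we may truncate this sum at an index independent of $m$. ∎

### 3.3 A counting lemma

**Lemma 3.3.1.** *Let $\mathcal M\subset K_\infty$ be a $K_m$-subspace of dimension at most $\ell$, and let $D\ge0$. The polynomial parts of the elements of $\mathcal M$ of degree at most $DQ^m$ form an $\mathbf F_q$-space of dimension at most $\ell(D+1)$.*

*Proof.* The dimension is the number of integers in $[0,DQ^m]$ that are degrees of elements of $\mathcal M$. Elements whose degrees are distinct modulo $Q^m$ are independent over $K_m$. So these integers lie in at most $\ell$ residue classes. ∎

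In the next lemma it is essential that $C$ does not depend on $T$ or $N$.

**Lemma 3.3.2.** *Given $s\ge1$ and $\eta>0$, there is a constant $C$ such that the following holds for all integers $T,N\ge1$ and all sufficiently large $m$. There are an integer $\ell\ge1$ and an $\mathbf F_q$-space $\mathcal B\subset\mathbf F_q[\theta]$ of dimension $\ell N$ such that:*

1. *each element of $\mathcal B$ has degree at most $(N+C)Q^m$;*
2. *each element of $\mathcal B$ is $U(\theta,B_m,y_m)$ for some $U$ in the finite set of polynomials with $\deg_tU\le CT$, $\deg_XU\le C$ and $\deg_yU<N$;*
3. *the products $\mathcal B\cdot V_m(s,T)$ span a $K_m$-space of dimension at most $(1+\eta)\ell$.*

*Proof.* Let $\ell_i=\dim_{K_m}V_m(is,iT)$. We have $\ell_i\le iT(is+1)^{r^2}$. If $Q^m\ge T$, then $1,\theta,\dots,\theta^{T-1}$ are independent over $K_m$, so $\ell_1\ge T$.

Choose $I$ with $(1+\eta)^{I-1}>I(Is+1)^{r^2}$. Then $\ell_{i+1}\le(1+\eta)\ell_i$ for some $i<I$. Put $\ell=\ell_i$, and choose a basis $b_1,\dots,b_\ell$ of $V_m(is,iT)$ among its defining generators. Let $\mathcal B$ be spanned by the $b_ky_m^a$ with $0\le a<N$.

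Property 3 holds because the products lie in $V_m((i+1)s,(i+1)T)$. Since $\deg b_k\le IT+Is\deg B_m$, properties 1 and 2 hold for a suitable $C$ once $Q^m\ge IT$. ∎

### 3.4 The Zariski closure

Let $F=K(y)$, regarded as a function field with field of constants $K$. Localizing $\mathcal S$ at $\det X$ and at the nonzero elements of $\mathbf F_q[t,y]$ gives an $F$-algebra $\mathcal O$. Its spectrum is an integral closed subscheme $Z\subset\mathrm{GL}_{r,F}$. Elements of $\mathcal O$ still define sequences in $K$, for large $n$.

The shift extends to an injective $K$-algebra endomorphism of $\mathcal O$. Let $\mathcal O_s$ be the $F$-span of the monomials of degree at most $s$ in $X$. Since $B(\theta,y)$ is invertible over $F$, the set $\sigma(\mathcal O_s)$ spans $\mathcal O_s$. Hence $\sigma$ takes $F$-bases of $\mathcal O_s$ to $F$-bases. Likewise $\mathcal O=F\cdot\sigma(\mathcal O)$, so $\sigma$ is finite.

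**Lemma 3.4.1.** *The scheme $Z$ is smooth over $F$, and $\operatorname{Pic}Z$ is torsion.*

*Proof.* Put $\mathbb L=\mathbf C_\infty((z))$ and $\Xi=\Pi\Theta^{-1}\in\mathrm{GL}_r(\mathbb L)$. By (1), a polynomial $G\in\mathbf C_\infty[X,y]$ vanishes at $(\Xi,y(z))$ if and only if it vanishes at $(B_n,y_n)$ for all large $n$. These points are $K$-rational. Expanding the coefficients of $G$ in a $K$-basis therefore shows that $X\mapsto\Xi$ embeds $\mathcal O\otimes_F\mathbf C_\infty(y)$ in $\mathbb L$. Since $dy/dz\ne0$, the field $\mathbb L$ is separable over $\mathbf C_\infty(y)$. So $Z$ is geometrically reduced.

The ideal of the translate $Z_{\mathbb L}\Xi^{-1}$ is generated by the $G(X\Xi,y(z))$, with $G$ in the ideal of $Z$. As $\Xi(z^Q)=\Xi B(\theta,y(z))$, this ideal is stable under the substitution $z\mapsto z^Q$ on coefficients. The reduced echelon basis of a finite-dimensional stable subspace is fixed by the substitution, so it has coefficients in $\mathbf C_\infty$. Hence $Z_{\mathbb L}=\Gamma_{\mathbb L}\Xi$ for a reduced closed subscheme $\Gamma\subset\mathrm{GL}_{r,\mathbf C_\infty}$.

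The closed condition $xx'^{-1}\in\Gamma$ on pairs of points of $Z_{\mathbf C_\infty(y)}$ holds when $x'$ is the generic point $\Xi$. It therefore holds identically. Thus $\Gamma\Gamma^{-1}\subset\Gamma$, so $\Gamma$ is a smooth linear algebraic group and $Z$ is smooth.

By [FI], the Picard group of $\Gamma_{\overline{\mathbb L}}$ is finite. A power of any line bundle on $Z$ thus becomes trivial over some extension of $F$, and hence, by specialization, over a finite one. Taking the norm shows that the line bundle is torsion. ∎

Let $F'$ be the algebraic closure of $F$ in $\mathcal O$, with $F$-basis $c_1,\dots,c_e$. By Lemma 3.4.1, $F'/F$ is separable and $Z$ is geometrically integral over $F'$.

Fix an $F'$-basis of $\mathcal O$. For nonzero $\mathbf u\in\mathcal O^d$, let $\mathsf h(\mathbf u)$ be the projective Weil height of the vector of all its coefficients, normalized so that $(1:y)$ has height $1$. The analogous height on an $F$-space with a chosen basis is written $h_F$. The properties of these heights that we need are collected in Lemma A.1.

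### 3.5 Canonical heights

**Proposition 3.5.1.** *For nonzero $\mathbf u\in\mathcal S^d$, the limit $H(\mathbf u)=\lim_jQ^{-j}\mathsf h(\sigma^j\mathbf u)$ exists and is rational.*

*Proof.* Multiplying $\mathbf u$ by a power of $\det X$ changes $\mathsf h(\sigma^j\mathbf u)$ by $O(1)$. So we may assume that all $c_i\mathbf u$ lie in $\mathcal O_s^d$. Put
$$\mathbf v=c_1\mathbf u\wedge\dots\wedge c_e\mathbf u\in\textstyle\bigwedge_F^e\mathcal O_s^d,\qquad\mathbf v_j=\sigma^j\mathbf v.$$
The vector $\mathbf v_j$ is nonzero and $\sigma(F')\subset F'$, so $\mathbf v_j$ is a Plücker vector of $F'\sigma^j\mathbf u$. By Lemma A.1(1), it suffices to study $h_F(\mathbf v_j)$.

In a fixed basis we have $\mathbf v_{j+1}(y)=G(y)\mathbf v_j(y^Q)$, with $G$ invertible over $F$. For $P\in\mathbf P^1(\overline K)$, set
$$\epsilon_{j,P}=\operatorname{ord}_P\mathbf v_{j+1}-Q\operatorname{ord}_{P^Q}\mathbf v_j,$$
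where the order of a vector is the least order of a coordinate. These integers are bounded. They vanish outside the finite set $\Sigma$ of poles of $G$ and $G^{-1}$. Since $h_F=-\sum_P\operatorname{ord}_P$, we obtain
$$\lim_jQ^{-j}h_F(\mathbf v_j)=h_F(\mathbf v)-\sum_{P\in\Sigma}\sum_{j\ge0}Q^{-j-1}\epsilon_{j,P}.\tag{2}$$
We treat separately the points that are periodic under $P\mapsto P^Q$ and those that are not.

*(a) Periodic points.* The sum over a cycle of length $g$ telescopes. Up to an integer, it is the sum over the cycle of the numbers
$$o_P(\mathbf v)=\lim_jQ^{-gj}\operatorname{ord}_P(\sigma^{gj}\mathbf v).$$
This limit exists for every nonzero vector, because $\operatorname{ord}_P\circ\,\sigma^g-Q^g\operatorname{ord}_P$ is bounded. The function $o_P$ is ultrametric, and for $a\in F$ it satisfies
$$o_P(a\sigma^{gi}\mathbf v)=\operatorname{ord}_Pa+Q^{gi}o_P(\mathbf v).$$
Choose a nontrivial relation $\sum_ia_i\sigma^{gi}\mathbf v=0$. Two of its nonzero terms have the same value under $o_P$. Therefore $o_P(\mathbf v)$ is rational.

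*(b) Non-periodic points.* Let $P\in\overline K\setminus\overline{\mathbf F}_q$. We claim that $\operatorname{ord}_P\mathbf v_j$ is eventually constant. Applied to $P$ and $P^Q$, this shows that $\epsilon_{j,P}$ is eventually constant, so that $P$ contributes a rational number to (2).

The points $P_i=P^{Q^i}$ are distinct. For large $i$ we have $P_i\notin\Sigma$ and $\operatorname{ord}_{P_i}\mathbf v=0$, and consequently $\operatorname{ord}_{P_i}\mathbf v_j=0$ for all $j$. It follows that $\operatorname{ord}_P\mathbf v_j$ is bounded in $j$.

Write $\mathbf v_{i+j}=G_i(y)\mathbf v_j(y^{Q^i})$, where $G_i=G(y)\cdots G(y^{Q^{i-1}})$. The order of $G_i$ at $P$ is bounded below independently of $i$. For large $i$, the difference $\mathbf v_j(y^{Q^i})-\mathbf v_j(P_i)$ vanishes at $P$ to order at least $Q^i$. So for any sufficiently large $i$,
$$\operatorname{ord}_P\mathbf v_{i+j}=\operatorname{ord}_P\big(G_i(y)\mathbf v_j(P_i)\big)\qquad\text{for all }j.$$
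This order is determined by which of finitely many $\overline K$-linear forms vanish at $\mathbf v_j(P_i)$. It remains to show that each such form vanishes for all large $j$ or for no large $j$.

Let $B^{[j]}(y)=B(\theta,y)\cdots B(\theta,y^{Q^{j-1}})$, so that $\sigma^jX=XB^{[j]}$. The coordinates of $\mathbf v_j$ are fixed polynomials over $F$ in the entries of $B^{[j]}$ and in finitely many functions $a(y^{Q^j})$ with $a\in F$. Fix $i$ so large that their coefficients are regular at $P_i$.

Choose an absolute value on $\overline K$ with $|P|>1$. Since $y(z)$ has a pole at $0$, the completion contains a point $z_*$ with $0<|z_*|<1$ and $y(z_*)=P_i$. By (1), for large $j$,
$$B^{[j]}(P_i)=\Theta(z_*)\Theta(z_*^{Q^j})^{-1},\qquad P_i^{Q^j}=y(z_*^{Q^j}).$$
Thus any linear form in $\mathbf v_j(P_i)$ is the value at $z_*^{Q^j}$ of a fixed function meromorphic at $0$. Such a function is either identically zero or has no zeros on a small punctured disc. This proves the claim. ∎

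### 3.6 The height formula

**Theorem 3.6.1.** *For nonzero $\mathbf u\in\mathcal S^d$, the ratio $h(\mathbf u_n)/Q^n$ converges to a rational number. If the coordinates of $\mathbf u$ have no common prime divisor on $Z$, the limit is $H(\mathbf u)$.*

*Proof.* Let $\Delta$ be the greatest common divisor on $Z$ of the coordinates $u_i$. By Lemma 3.4.1, $a\Delta=\operatorname{div}g$ for some $a\ge1$ and $g\in\mathcal O$. After multiplication by a unit of $\mathcal O$, the vector $(u_i^a/g)_i$ lies in $\mathcal S^d$. Its coordinates have no common prime divisor, and its $n$-th term has height $a\,h(\mathbf u_n)$. By Proposition 3.5.1, it is thus enough to prove the second assertion. Let $s\geq1$ bound the degree of $\mathbf u$ in $X$.

*Upper bound.* Fix an $F$-basis of $F'\mathcal O_s^d$. By Lemma A.1(2), some nonzero $F'$-multiple of $\sigma^j\mathbf u$ has coordinates in $K[y]$ of degree at most $\mathsf h(\sigma^j\mathbf u)+O(1)$. Taking $m$-th terms gives
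$$\limsup_m\,h(\mathbf u_{m+j})/Q^m\le\mathsf h(\sigma^j\mathbf u)+O(1),$$
with $O(1)$ independent of $j$. Dividing by $Q^j$ and letting $j\to\infty$ yields $\limsup h(\mathbf u_n)/Q^n\le H(\mathbf u)$.

*Lower bound.* Let $\beta>\liminf h(\mathbf u_n)/Q^n$ and $0<\eta<1$. Take $C$ from Lemma 3.3.2, and fix $j$.

Since $\sigma$ is finite, the coordinates of $\sigma^j\mathbf u$ have no common prime divisor. By Lemma A.1(5), they have two $\mathbf F_q[\theta]$-linear combinations $U\neq0$ and $V$, with no common prime divisor, such that $\mathsf h(U,V)=\mathsf h(\sigma^j\mathbf u)$. Choose $T$ with $U_m,V_m\in V_m(s,T)$, and let $N$ be the least positive integer satisfying
$$2N>(1+\eta)(N+C+1+\beta Q^j).\tag{3}$$

For infinitely many $m$, the primitive vector $(x_1,x_2)$ proportional to $(U_m,V_m)$ has degree at most $\beta Q^{m+j}$. For such $m$, take $\mathcal B$ from Lemma 3.3.2 and consider the map
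$$\mathcal B^2\to\mathbf F_q[\theta],\qquad(b_1,b_2)\mapsto b_1x_2-b_2x_1.$$
Its image lies in a $K_m$-space of dimension at most $(1+\eta)\ell$, and consists of polynomials of degree at most $(N+C+\beta Q^j)Q^m$. By Lemma 3.3.1 and (3), the kernel is nonzero.

The elements of $\mathcal B$ come from a finite set of polynomials independent of $m$. Hence one nonzero pair $(U',V')\in\mathcal S^2$, of degree at most $C$ in $X$ and less than $N$ in $y$, satisfies $U'_mV_m=V'_mU_m$ for infinitely many $m$. By Lemma 3.2.2, $U'V=V'U$.

Since $Z$ is normal and $U,V$ have no common prime divisor, $(U',V')=b(U,V)$ for some $b\in\mathcal O$. Parts 2, 3 and 4 of Lemma A.1 now give
$$\mathsf h(\sigma^j\mathbf u)=\mathsf h(U,V)\le\mathsf h(U',V')+O(1)\le N+O(1),$$
where $O(1)$ depends on $s$ and $C$ but not on $j$. Divide by $Q^j$ and let $j\to\infty$. We obtain $H(\mathbf u)\le\beta(1+\eta)/(1-\eta)$, which proves the lower bound. ∎

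## 4 Exponents of periods

Let $\mathcal K$ be the fraction field of $\mathcal S$. A subspace $W\subset\mathcal K^d$ determines subspaces $W_n\subset K^d$ of the same dimension, for large $n$. Applying Theorem 3.6.1 to a Plücker vector shows that
$$\hat h(W)=\lim_nh(W_n)/Q^n$$
exists and is rational. We will show that every exponent is computed by such a subspace.

### 4.1 The envelope of a sequence of approximations

**Definition 4.1.1.** Let $\mathbf x_n\in\mathbf F_q[\theta]^d$ be nonzero vectors, indexed by an infinite set $\mathcal N$ of positive integers. A subspace $W\subset\mathcal K^d$ is an **envelope** of $(\mathbf x_n)$ if:

1. $\mathbf x_n\in W_n$ for all large $n\in\mathcal N$;
2. for each $j\ge0$ and $\mathbf b\in\mathcal S^d$, and for all large $n\in\mathcal N$, the relation $\mathbf b_{n-j}\cdot\mathbf x_n=0$ implies $\mathbf b_{n-j}\in W_n^\perp$.

**Lemma 4.1.2.** *After passing to a subsequence and shifting the index by a constant, an envelope exists.*

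*Proof.* Choose $j_0\ge0$ and $W$, with $\dim W$ minimal, such that $\mathbf x_{n+j_0}\in W_n$ for infinitely many $n$. Keep only those $n$, and shift the index by $j_0$. If condition 2 failed for $j$ and $\mathbf b$, then $\sigma^jW\cap\mathbf b^\perp$ would contradict minimality. Here $\sigma^jW$ is the subspace with terms $W_{n+j}$. ∎

**Proposition 4.1.3.** *Let $W$ be an envelope of $(\mathbf x_n)$, of dimension $k$. Let $\mathbf e_1,\dots,\mathbf e_k\in\mathcal R^d$ be nonzero, and let $\alpha_1,\dots,\alpha_k$ be real. Suppose that for large $n\in\mathcal N$ we have*
$$\mathbf x_n=\sum_{i=1}^kx_{i,n}\mathbf e_{i,n},\qquad x_{i,n}\in K_\infty,\qquad\deg(x_{i,n}\mathbf e_{i,n})\le\alpha_iQ^n.$$
*Then $\alpha_1+\dots+\alpha_k\ge\hat h(W)$.*

*Proof.* Choose a basis $\mathbf a_1,\dots,\mathbf a_{d-k}\in\mathcal S^d$ of $W^\perp$. Put $\mathbf w_0=1$ and $\mathbf w_i=\mathbf a_1\wedge\dots\wedge\mathbf a_i$. Take $s\geq1$ as in Lemma 3.2.3 for all coordinates of the $\mathbf e_i$ and $\mathbf w_i$. Fix an integer $D$ larger than all $|\alpha_i|$ and all $h(\mathbf w_{i,n})/Q^n$.

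Let $\eta>0$, and take $C$ from Lemma 3.3.2. Now fix $j$, put $N=DQ^j$, and write $m=n-j$.

Lemma 3.2.2 gives $\deg x_{i,n}\le O(Q^n)$. So by Lemma 3.2.3 there is a $T$ with the following two properties for large $n\in\mathcal N$. The coordinates of the $\mathbf w_{i,n}$ lie in $V_m(s,T)$, and there are $\mathbf e'_i\in V_m(s,T)^d$ with
$$\deg\big(x_{i,n}(\mathbf e_{i,n}-\mathbf e_i')\big)<-(N+C)Q^m.$$
Take $\mathcal B$ and $\ell$ from Lemma 3.3.2, and write $\ell'=(1+\eta)\ell$. We bound the image and the kernel of
$$\phi:\mathcal B^d\to\mathbf F_q[\theta],\qquad\mathbf b\mapsto\mathbf b\cdot\mathbf x_n.$$

*The image.* The polynomial $\phi(\mathbf b)$ is the sum of the polynomial parts of the series $x_{i,n}(\mathbf b\cdot\mathbf e_i')$. As $\mathbf b$ varies, the $i$-th series stays in a $K_m$-space of dimension at most $\ell'$, and has degree at most $(N+C+\alpha_iQ^j)Q^m$. By Lemma 3.3.1,
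$$\dim\operatorname{im}\phi\le\ell'\Big(k(N+C+1)+Q^j\sum_i\alpha_i\Big).$$

*The kernel.* The elements of $\mathcal B^d$ are $m$-th terms of finitely many vectors of $\mathcal S^d$. Since $W$ is an envelope, $\ker\phi\subset W_n^\perp$ for large $n\in\mathcal N$. Filter $\ker\phi$ by its intersections with the spans of $\mathbf a_{1,n},\dots,\mathbf a_{i,n}$.

Let $\boldsymbol\omega_i$ be the primitive vector proportional to $\mathbf w_{i,n}$, and let $h_i$ be its degree. For $\mathbf b$ in the $i$-th step of the filtration, write $\boldsymbol\omega_{i-1}\wedge\mathbf b=c(\mathbf b)\boldsymbol\omega_i$. The kernel of $c$ is the preceding step.

Because $\boldsymbol\omega_i$ is primitive, $c(\mathbf b)$ is a polynomial. Its degree is at most $(N+C)Q^m+h_{i-1}-h_i$. It is also a fixed multiple of one coordinate of $\mathbf w_{i-1,n}\wedge\mathbf b$, so it stays in a $K_m$-space of dimension at most $\ell'$. Apply Lemma 3.3.1 and sum over $i$. Since $h_0=0$ and $h_{d-k}=h(W_n)$, we get
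$$\dim\ker\phi\le\ell'\big((d-k)(N+C+1)-h(W_n)/Q^m\big).$$

The two dimensions add up to $d\ell N$. Dividing by $\ell'Q^j$ gives
$$\frac{dD}{1+\eta}\le dD+\frac{d(C+1)}{Q^j}+\sum_i\alpha_i-\frac{h(W_n)}{Q^n}.$$
We conclude by letting $n\to\infty$, then $j\to\infty$, and finally $\eta\to0$. ∎

### 4.2 Rationality

**Theorem 4.2.1.** *Let $L_1,\dots,L_d$ be independent linear forms on $K_\infty^d$ whose coefficients are periods, and let $c_1,\dots,c_d$ be integers. Put $\|\mathbf x\|_\tau=\max_i(\deg L_i(\mathbf x)+c_i\tau)$. Then*
$$\gamma=\liminf_{\tau\to\infty}\ \frac1\tau\min_{0\ne\mathbf x\in\mathbf F_q[\theta]^d}\|\mathbf x\|_\tau$$
*is a rational number.*

*Proof.* Clearly $\min c_i\le\gamma\le\max c_i$. By Lemma 2.3, we may assume that the coefficients lie in the ring $\mathcal R$ of a single period system.

For a subspace $W\subset\mathcal K^d$ of dimension $k\ge1$ with Plücker vector $\mathbf w$, define
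$$f_W(\tau)=\hat h(W)-\delta(\mathbf w)+\max_{|I|=k}\big(\delta(L_I\mathbf w)+c_I\tau\big).$$
Here $\delta(\mathbf w)$ is the maximum over the coordinates, and $\delta(0)=-\infty$. By Theorem 3.6.1 and Lemma 3.2.2, $f_W$ is a maximum of affine functions with rational coefficients.

The primitive Plücker vector $\boldsymbol\omega_n$ of $W_n$ satisfies $\|\boldsymbol\omega_n\|_{\tau Q^n}=f_W(\tau)Q^n+o(Q^n)$. So (N2) gives
$$k\gamma\le f_W(\tau)/\tau\qquad\text{for all }\tau>0.\tag{4}$$
We will find $W$ and $\tau_*$ for which equality holds.

Choose vectors $\mathbf x_n$ and numbers $Q^n\le\tau_n<Q^{n+1}$, for $n$ in an infinite set, such that $\|\mathbf x_n\|_{\tau_n}/\tau_n\to\gamma$. After applying Lemma 4.1.2 and passing to a further subsequence, we may assume that $(\mathbf x_n)$ has an envelope $W$ and that $\tau_n/Q^n\to\tau_*>0$. Then
$$\|\mathbf x_n\|_{\tau_*Q^n}=\gamma\tau_*Q^n+o(Q^n).$$

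Over the valued field $\operatorname{Frac}\mathcal R$, consider the norms $\delta$ and $\delta_*(\mathbf v)=\max_i(\delta(L_i\mathbf v)+c_i\tau_*)$. By (N1), the extension of $W$ to this field has a basis $\mathbf e_1,\dots,\mathbf e_k\in\mathcal R^d$ orthogonal for both. Hence
$$\sum_i\big(\delta(\mathbf e_i)-\delta_*(\mathbf e_i)\big)=\delta(\mathbf w)-\delta_*(\mathbf w)=\hat h(W)-f_W(\tau_*).$$

Write $\mathbf x_n=\sum_ix_{i,n}\mathbf e_{i,n}$. Wedging with all the basis vectors except the $i$-th, and using (N1), we find
$$\deg(x_{i,n}\mathbf e_{i,n})\le\big(\gamma\tau_*+\delta(\mathbf e_i)-\delta_*(\mathbf e_i)+o(1)\big)Q^n.$$
Proposition 4.1.3 now gives $k\gamma\tau_*\ge f_W(\tau_*)$.

By (4), $k\gamma$ is therefore the minimum of $f_W(\tau)/\tau$ over $\tau>0$, and this minimum is attained. As a function of $1/\tau$, the ratio is piecewise affine with rational coefficients. Its minimum is taken at a corner or on a constant piece, so it is rational. ∎

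We can now prove the main theorem, stated in Section 1.1.

*Proof of Theorem 4.2.2.* Give weight $1$ to the form $L=x_0+\sum x_i\xi_i$, and weight $0$ to $x_1,\dots,x_n$. Then $\gamma=1/(1+w(\boldsymbol\xi))$. If instead we give weight $1$ to the forms $x_0\xi_i-x_i$ and weight $0$ to $x_0$, then $\gamma=1/(1+\lambda(\boldsymbol\xi))$. By Theorem 4.2.1, both exponents are rational or infinite. Since $\lambda(\boldsymbol\xi)\le w(\xi_1)$, it remains to exclude $\gamma=0$ in the first case.

Suppose that $\gamma=0$, and take $W$ and $\tau_*$ as in the preceding proof, so that $f_W(\tau_*)=0$. The norms $\|\mathbf x\|_\tau$ of nonzero polynomial vectors are bounded below uniformly in $\tau\ge0$. So by (N2), for *every* large $m$, the space $W_m$ has a basis of polynomial vectors $\mathbf x$ with
$$\deg\mathbf x=o(Q^m),\qquad\deg L(\mathbf x)\le-\tau_*Q^m+o(Q^m).\tag{5}$$

The sums $W+\sigma W+\dots+\sigma^iW$ stabilize at a subspace $W'$ with $\sigma W'=W'$. Thus $W'_m$ is a nonzero subspace of $K^{n+1}$ that does not depend on $m$, for large $m$. It too has a basis satisfying (5).

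Express a fixed nonzero vector of this subspace in that basis. By Cramer's rule, the coefficients have degree at most $o(Q^m)$. Letting $m\to\infty$ shows that $L$ vanishes on the vector. This contradicts the linear independence of $1,\xi_1,\dots,\xi_n$. ∎

### 4.3 Powers of the Carlitz period

We now prove Theorem 4.3.1. Fix $s\ge1$. Let $\rho=q$ if $q-1$ divides $s$, and let $\rho=(q-1)/\gcd(s,q-1)$ otherwise. In both cases $\rho\ge2$. Put
$$g(z)=\prod_{i\ge1}(1-\theta z^{q^i})\in\mathbf F_q[\theta][[z]].$$

**Lemma 4.3.2.** *If $P_1,P_2\in K[z]$ have degree at most $D$ and are not both zero, then $\operatorname{ord}_z(P_1g^s-P_2)\le\rho D+O(1)$.*

*Proof.* Suppose that $\psi\in\mathbf F_q[\theta][[z]]$ specializes at $\theta=1$ to a series of degree $\rho$ over $\mathbf F_q(z)$. Then the bound holds with $\psi$ in place of $g^s$. Indeed, scale $(P_1,P_2)$ so that it is integral and nonzero at $\theta=1$. Specializing can only increase the order, and Liouville's inequality applies to the specialization.

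The specialization $\bar g$ of $g$ satisfies $\bar g^{\,q-1}=(1-z)^{-q}$. If $q-1$ does not divide $s$, then $\bar g^s$ has degree $\rho$ by Kummer theory, and we take $\psi=g^s$.

If $q-1$ divides $s$, then $\bar g^s$ is rational. We have
$$g/\bar g\equiv1-(\theta-1)\varphi^q\pmod{(\theta-1)^2},\qquad\varphi=\sum_{i\ge0}\Big(\frac z{1-z}\Big)^{q^i}.$$
Since $\varphi-\varphi^q=z/(1-z)$ has a simple pole, $\varphi$ is separable of degree $q$. Write $s=p^as'$ with $p\nmid s'$, and take
$$\psi=\big((g/\bar g)^s-1\big)\big/(\theta-1)^{p^a}.$$
This specializes to $-s'\varphi^{qp^a}$, which has degree $q$. As $g^s$ is a nonconstant affine function of $\psi$ over $K(z)$, the bound for $g^s$ follows. ∎

*Proof of Theorem 4.3.1.* Let $\xi=g(1/\theta)=1/\pi_0$. If $q-1$ divides $s$, then $\zeta(s)\in K^\times\pi_0^s$ by Carlitz [Ca]. So it is enough to study $\mu(\xi^s)$.

We use the period system $\Psi=\theta^{-q}\prod_{i\ge1}(1-t/\theta^{q^i})$, for which $Q=q$ and $y=1/z$. Then $\xi^s\in\mathcal R$ and $\mathcal O=F[a,a^{-1}]$, where
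$$a_n=\prod_{i=1}^n(1-\theta^{1-q^i})=\xi/g(z_n).$$
Since $\xi$ is transcendental [Wa], its powers are linearly independent over $K((z))$ inside $\mathbf C_\infty((z))$. Hence the powers of $a$ form an $F$-basis of $\mathcal O$. In particular $F'=F$, and we use this basis to define $\mathsf h$.

Apply the proof of Theorem 4.2.1 to the forms $x_1\xi^s-x_2$ and $x_1$, with weights $1$ and $0$. Here $\gamma=1/\mu(\xi^s)\le1/2$. If the envelope $W$ has dimension $2$, then $\gamma=1/2$ and $\mu(\xi^s)=2\le\rho$.

Otherwise $W$ is spanned by a vector $\mathbf w=(V,U)\in\mathcal S^2$ whose coordinates are coprime in $\mathcal O$. Put $\nu=\delta(\mathbf w)-\delta(V\xi^s-U)$. As $\gamma<1$, we have $\nu>0$, and so $\delta(V)=\delta(\mathbf w)$. By Theorem 3.6.1, $f_W(\tau)=H(\mathbf w)+\max(0,\tau-\nu)$. Therefore $\gamma=H(\mathbf w)/\nu$.

Write $V=\sum v_ka^k$ and $U=\sum u_ka^k$, with coefficients in $K(z)$. The Laurent series attached to $V\xi^s-U$ in Lemma 3.2.2 is
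$$\sum_k(v_{k-s}g^s-u_k)\,g^{-k}\xi^k.$$
Since $\xi$ is transcendental, its order is the least order of a summand. The same holds for $V$. Choosing $k$ with $\operatorname{ord}_zv_{k-s}$ minimal, we obtain $\operatorname{ord}_z(g^s-u_k/v_{k-s})\ge\nu$.

The rational function $u_k/v_{k-s}$ has degree at most $\mathsf h(\mathbf w)$. So Lemma 4.3.2 gives $\nu\le\rho\,\mathsf h(\mathbf w)+O(1)$. The same argument applies to $\sigma^j\mathbf w$, with $q^j\nu$ in place of $\nu$ and the same constant. Letting $j\to\infty$ gives $\nu\le\rho H(\mathbf w)$, that is, $\mu(\xi^s)\le\rho$.

For the lower bounds, the fraction $a_n^s$ has height at most $sq^{n+1}/(q-1)$, and $\deg(\xi^s-a_n^s)\le1-q^{n+1}$. Hence $\mu(\xi^s)\ge(q-1)/s$. Finally, $a_{n-1}^{q-1}/(1-\theta^{1-q^n})$ has height at most $q^n$, and differs from $\xi^{q-1}$ by a series of degree at most $q-q^{n+1}$. Hence $\mu(\xi^{q-1})\ge q$. ∎

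### 4.4 Failure of rationality

In part (b) of the proof of Proposition 3.5.1, the matrix $\Theta$ forced certain sequences to be eventually zero or eventually nonzero. General recurrences in characteristic $p$ do not behave this way. For $j\ge1$, the polynomial
$$u_j=(\theta+1)^j-\theta^j-1$$
vanishes exactly when $j$ is a power of $p$ [Le]. We will build this sequence into the denominators of a family of approximations.

*Proof of Theorem 4.4.1.* Write $[i]=\theta^{q^i}-\theta$, and define
$$R_n=\theta^n+\theta^{-3}+\sum_{i=1}^{n-1}\Big(\frac{u_{n-i}}{[i]^2}+\frac1{[i]}\Big),\qquad S_n=\sum_{m=1}^{n-1}\sum_{a=1}^{q-1}R_m^{a-1}\theta^{-aq^m}.$$
Since $\deg R_n=n$, the limit $\xi=\lim S_n$ exists.

*The functional equation.* Let $\mathbf s_n$ be the row vector of monomials of degree at most $q-2$ in the five quantities
$$\theta^n,\qquad\sum_{i=1}^{n-1}[i]^{-1},\qquad\sum_{i=1}^{n-1}\lambda^{n-i}[i]^{-2}\quad(\lambda=1,\ \theta,\ \theta+1).$$
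Then $\mathbf s_{n+1}=\mathbf s_nM_0(\theta^{-q^n})$ for a matrix $M_0(z)$ over $K[z/(1-\theta z)]$ with nonzero determinant. Also $S_{n+1}-S_n=\mathbf s_n\mathbf v(\theta^{-q^n})$ for a column vector $\mathbf v$ over $zK[z]$.

The equation $\mathbf f_0(z)=\mathbf v(z)+M_0(z)\mathbf f_0(z^q)$ has a unique solution over $zK[[z]]$. It converges for $|z|<|\theta|^{-1}$, and iterating the equation gives $\xi=\mathbf s_1\mathbf f_0(\theta^{-q})$. Appending the coordinate $1$ and making a constant change of basis gives a vector $\mathbf f$ of the required form, with $\xi$ a coordinate of $\mathbf f(\theta^{-q})$.

*The approximations.* Put $\beta_n=S_n+1/(\theta^{q^n}-R_n)$. Expanding the geometric series shows that
$$\deg(\xi-\beta_n)=-q^{n+1}+(q-1)n$$
for large $n$.

We next compute the degree of the denominator of $\beta_n$. Set $\epsilon_j=1$ if $j$ is a power of $p$, and $\epsilon_j=2$ otherwise. Let $P$ be a prime of degree $n-j>n/2$, with $j\geq1$. Among $[1],\dots,[n-1]$ it divides only $[n-j]$, and it does so once. Thus $R_n$ has a pole of order $\epsilon_j$ at $P$.

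For fixed $j$ and large $n$, the pole of $S_n$ at $P$ has order $(q-2)\max_{i<j}\epsilon_i$, read as $0$ when $j=1$. Indeed, $\theta^{q^{n-j+i}}\equiv\theta^{q^i}\pmod P$. So for $j\ge2$ the leading coefficient is congruent to
$$\sum_{1\le i<j}u_i^{q-2}\theta^{-(q-1)q^i},$$
or to the same sum without the factors $u_i^{q-2}$ if these all vanish. This element of $K$ does not depend on $n$. It is nonzero, because its last nonzero term has the largest pole at $\theta$.

The primes of degree $i$ have total degree $q^i+O(q^{i/2})$. At primes other than $\theta$, the poles of $R_n$ and $S_n$ have bounded order. At $\theta$, their orders are $3$ and $(q-1)q^{n-1}+O(1)$ respectively.

The denominator of $1/(\theta^{q^n}-R_n)$ has degree $q^n$ plus the degree of the denominator of $R_n$. It is prime to the denominator of $R_n$, so its common factor with the denominator of $S_n$ has degree $O(q^{n/2})$. Altogether, the denominator of $\beta_n$ has degree $(c+o(1))q^n$, where
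$$c=2-\frac1q+\sum_{j\ge1}\epsilon_jq^{-j}+(q-2)\sum_{j\ge2}q^{-j}\max_{i<j}\epsilon_i.$$
We have $c<3$. Since $\max_{i<j}\epsilon_i=2$ for $j\ge4$, the number $c+\sum_{k\ge0}q^{-p^k}$ is rational. Hence $c$ is transcendental by [M29].

*The exponent.* The $\beta_n$ show that $\mu(\xi)\ge q/c$. Let $\beta$ be any other fraction, with denominator of large degree $D$. Fix a small $\eta>0$, and choose $n$ minimal with $(q-c-\eta)q^n>D$. Then
$$\deg(\beta_n-\beta)\ge-D-(c+o(1))q^n>\deg(\xi-\beta_n),$$
so $\deg(\xi-\beta)=\deg(\beta_n-\beta)$. By minimality, $q^n\le qD/(q-c-\eta)$.

The fractions other than the $\beta_n$ therefore contribute an exponent of at most $1+cq/(q-c)$. This is smaller than $q/c$ when $q\ge16$ and $c<3$. We conclude that $\mu(\xi)=q/c$, which is transcendental. ∎

## Appendix: Heights

We record the properties of heights used in Section 3, keeping the notation of Section 3.4.

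**Lemma A.1.** *Fix $d\geq1$ and a finite-dimensional $F'$-subspace $\mathcal V\subset\mathcal O$. The following hold for nonzero $\mathbf u\in\mathcal V^d$ and $b\in\mathcal V$, with constants independent of $\mathbf u$ and $b$.*

1. *$h_F(c_1\mathbf u\wedge\dots\wedge c_e\mathbf u)=e\,\mathsf h(\mathbf u)+O(1)$.*
2. *$\min_{c\in F'^\times}h_F(c\mathbf u)=\mathsf h(\mathbf u)+O(1)$.*
3. *$\mathsf h(b\mathbf u)=\mathsf h(b)+\mathsf h(\mathbf u)+O(1)$.*
4. *The elements of $\mathcal O$ that are quotients of two elements of $\mathcal V$ span a finite-dimensional space.*
5. *If the coordinates of $\mathbf u$ have no common prime divisor on $Z$, then they have $\mathbf F_q[\theta]$-linear combinations $U\ne0$ and $V$, with no common prime divisor, such that $\mathsf h(U,V)=\mathsf h(\mathbf u)$.*

*Proof.* (1) Over $\overline F$, the space $\mathcal V^d$ splits according to the embeddings of $F'$. The wedge becomes a scalar multiple of the tensor product of the $e$ conjugates of $\mathbf u$, and heights add under tensor products.

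(2) The subspace $F'\mathbf u$ has an $F$-basis whose heights add up to its own height, namely a reduced basis over $K[y]$. With (1), this gives the upper bound for the minimum. For the lower bound, the height of the subspace is at most $\sum_ih_F(c_ic\mathbf u)\le e\,h_F(c\mathbf u)+O(1)$.

(3) Since $Z$ is geometrically integral over $F'$, multiplication defines a morphism from $\mathbf P(\mathcal V)\times\mathbf P(\mathcal V^d)$ to a projective space. It pulls back $\mathcal O(1)$ to $\mathcal O(1,1)$. The assertion is now the functoriality of Weil heights.

(4) Choose a normal projective compactification of $Z$. Each boundary valuation takes finitely many values on $\mathcal V\setminus\{0\}$. So the quotients in question have bounded poles, and they lie in the space of sections of a fixed divisor.

(5) Let $U$ be a nonzero coordinate of $\mathbf u$. At all but finitely many places of $F'/K$, the coefficient vectors of $U$ and $\mathbf u$ have the same norm. We need a combination $V$ whose coefficient vector attains the norm of $\mathbf u$ at the remaining places, and which vanishes on no component of $\operatorname{div}U$. Each of these finitely many conditions excludes a proper subspace of the $K$-space of combinations. Since $K$ is infinite, such a $V$ exists, and we clear its denominators. ∎
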